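\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\gb}{\beta}
\newcommand{\gd}{\delta}
\newcommand{\gep}{\varepsilon}
\newcommand{\tf}{\textsc{f}}
\newcommand{\ann}{\mathrm{ann}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Essential singularity for the Random Walk Pinning Model]{The critical behavior of the free energy for the Random Walk Pinning Model: an essential singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
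We study the continuous time Random Walk Pinning Model on $\Z^d$, $d\ge3$, in which a walk $X$ receives a reward $\gb$ per unit of time spent on a quenched walk $Y$ of jump rate $\rho>0$. Berger and Lacoin proved that the free energy is at most quadratic at the critical point $\gb_c$. We find its true behavior. (1) The transition is of infinite order: the free energy at $\gb_c+\gd$ is $\exp(-\gd^{-1/2+o(1)})$ for every symmetric irreducible kernel with finite variance. With one more logarithmic moment, and in particular for the simple random walk, it is $\exp(-(\mathsf K+o(1))/\sqrt\gd)$ for some $\mathsf K\in(0,\infty)$. This is the behavior predicted by Derrida and Retaux for depinning with disorder. (2) At $\gb_c$ the partition function stays bounded almost surely, and its moment of order $2/d$ grows like the logarithm of the length.
\end{abstract}

\maketitle

\section{Model and results}

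\subsection{The random walk pinning model}

Fix $d\ge3$, $\rho>0$, and a symmetric irreducible probability kernel $J$ on $\Z^d$ with finite second moment. Two independent walks $X$ and $Y$ start at the origin and jump according to $J$, at rates $1$ and $\rho$. Their laws are $\P^X$ and $\P$, and $p_t(x):=\P^X(X_t=x)$. With $L_t(X,Y):=\int_0^t\ind_{\{X_a=Y_a\}}\dd a$, the pinned and free partition functions of the Random Walk Pinning Model (RWPM) are
\[
Z_t:=\E^X\big[e^{\gb L_t(X,Y)}\ind_{\{X_t=Y_t\}}\big],\qquad S_t:=\E^X\big[e^{\gb L_t(X,Y)}\big].
\]
The polymer measure $\mu^Y_{t,\gb}$ has density $e^{\gb L_t(X,Y)}\ind_{\{X_t=Y_t\}}/Z_t$ with respect to $\P^X$. We write $Z_{[a,b]}$ and $S_{[a,b]}$ for $Z_{b-a}$ and $S_{b-a}$ computed with the walk $Y_{a+\cdot}-Y_a$. By the Markov property,
\begin{equation}\label{super}
Z_{[a,c]}\ge Z_{[a,b]}Z_{[b,c]}\qquad\text{for }a\le b\le c.
\end{equation}

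\begin{proposition}[\cite{BS10}, see {\cite[Proposition 1.2]{BL11}}]\label{exist}
Almost surely,
\[
\lim_{t\to\infty}\frac1t\log Z_t=\sup_{t>0}\frac1t\E[\log Z_t]=:\tf(\gb,\rho).
\]
This quenched free energy is non-negative, and there is $\gb_c=\gb_c(\rho)$ such that $\tf(\gb,\rho)>0$ if and only if $\gb>\gb_c$.
\end{proposition}

\subsection{The pure model}

Averaging over $Y$ gives the homogeneous pinning of $X-Y$ at the origin, which is exactly solvable. The annealed free energy $\lim t^{-1}\log\E[Z_t]$ is positive exactly when $\gb>\gb_c^{\ann}:=(1+\rho)/\int_0^\infty p_t(0)\dd t$. It vanishes quadratically for $d=3$, linearly up to a logarithm for $d=4$, and linearly for $d\ge5$ \cite{BL11}.

\subsection{Harris criterion and disorder relevance}

With these exponents, the Harris criterion predicts that disorder is relevant for $d\ge4$, the case $d=3$ being marginal. Birkner and Sun proved that the critical point is shifted, in \cite{BS10} for $d\ge4$ (written for the simple random walk) and in \cite{BS11} for $d=3$. See \cite{BT10} for discrete time.

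\begin{theorem}[\cite{BS10,BS11}, as stated in {\cite[Theorem 1.5]{BL11}}]\label{shift}
For $d\ge3$ and $\rho>0$ one has $\gb_c>\gb_c^{\ann}$.
\end{theorem}

Building on this and on the argument of Giacomin and Toninelli \cite{GT06}, Berger and Lacoin \cite[Theorem 1.6]{BL11} obtained the smoothing inequality
\begin{equation}\label{old}
\tf(\gb_c+\gd,\rho)\le C_\rho\,\gd^2 .
\end{equation}
Their recent papers \cite{BL25a,BL25b} estimate the size of the shift and treat stable walks. To our knowledge \eqref{old} has remained the best bound at $\gb_c$, and no lower bound as $\gd\downarrow0$ was known.

Much more smoothing is expected. For disordered depinning, Tang and Chat\'e \cite{TC01} and Derrida and Retaux \cite{DR14} predicted a transition of Berezinskii--Kosterlitz--Thouless type, with free energy $\exp(-(\mathsf K+o(1))/\sqrt\gd)$. The rigorous results that we know of concern the recursive toy model of \cite{DR14}. For that model the exponent $1/2$ is proved in \cite{CDDHLS}, and the sharp form holds in an exactly solvable variant \cite{HMP}. McCulloch and Nahum \cite{MN26} argue, non-rigorously, for an infinite order transition in a problem that they expect to share its critical behavior with the RWPM. For the directed polymer in a random environment, Lacoin \cite{L25} proved that the free energy vanishes faster than any power, without a rate.

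\subsection{Order of the phase transition}

Our main result proves the prediction for the RWPM.

\begin{theorem}\label{main}
Let $d\ge3$ and $\rho>0$.
\begin{itemize}
\item[(i)] As $\gd\downarrow0$, one has $\tf(\gb_c+\gd,\rho)=\exp(-\gd^{-1/2+o(1)})$.
\item[(ii)] Suppose that for some $\gep>0$
\begin{equation}\label{H}
\sum_xJ(x)|x|^2\big(\log(2+|x|)\big)^\gep<\infty .
\end{equation}
Then there is $\mathsf K=\mathsf K(J,\rho)\in(0,\infty)$ such that, as $\gd\downarrow0$,
\[
\tf(\gb_c+\gd,\rho)=\exp\Big(-\frac{\mathsf K+o(1)}{\sqrt\gd}\Big).
\]
\end{itemize}
\end{theorem}

\begin{rem}\rm
The constant $\mathsf K$ is obtained as a limit and is not explicit. We do not know whether it exists when \eqref{H} fails.
\end{rem}

It was deduced from \eqref{old} in \cite{BL11} that the intersection time at $\gb_c$ is at most $t^{1/2+o(1)}$. It is in fact at most polylogarithmic.

\begin{cor}
As $t\to\infty$, one has $\E\big[\mu^Y_{t,\gb_c}(L_t(X,Y))\big]\le(\log t)^{3+o(1)}$. Under \eqref{H} the bound is $C(\log t)^3$.
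\end{cor}

\begin{proof}
Use the convexity of $\log Z_t$ in $\gb$, Proposition \ref{exist}, the bound $Z_t\ge p_t(Y_t)$ and \eqref{kernel} below. For $t\ge2$ they give
\[
\gd\,\E\big[\mu^Y_{t,\gb_c}(L_t(X,Y))\big]\le t\,\tf(\gb_c+\gd,\rho)+C\log t .
\]
Choose $\gd$ such that $\tf(\gb_c+\gd,\rho)=1/t$.
\end{proof}

\subsection{The partition function at the critical point}

The proof of Theorem \ref{main} starts from a description of the critical system.

\begin{theorem}\label{crit}
Let $d\ge3$, $\rho>0$ and $\gb=\gb_c$. There are $c,C>0$ such that, for $x\ge1$ and $t\ge2$,
\[
\P\Big(\sup_{a\ge0}S_a>x\Big)\le Cx^{-2/d},\qquad c\log t\le\E\big[S_t^{2/d}\big]\le C\log t .
\]
\end{theorem}

Let us describe the method. Theorem \ref{shift} implies that sums of partition functions are comparable to their largest term. It follows that favorable stretches of $Y$ are rare at large scales when $\gb=\gb_c$. An excursion of length $n$ between two stretches costs $n^{-d/2}$, which becomes $1/n$ when raised to the power $2/d$. Moments of order close to $2/d$ therefore satisfy an approximate Riccati equation in the logarithm of the length. This equation has a conserved quantity, and convexity forces that quantity to be asymptotically linear in $\gb-\gb_c$. Liouville's theorem then identifies the scaling limit of the flow.

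Several ingredients have precedents. Lemma \ref{rare} is a rare stretch argument as in \cite{GT06,BL11}. Fractional moment estimates for pinning come from \cite{DGLT,BS10}. The study of tails through stopping times follows work of Junk and Lacoin on directed polymers \cite{J22,JL25}, on which \cite{L25} also relies. The limiting equation is the Laplace transform of the one in \cite{DR14}, where its exponential solutions appear. The conserved quantity is modelled on an identity of Collet, Eckmann, Glaser and Martin \cite{CEGM}, and a linearization of the equation is used in \cite{CDDS}. Apart from classical facts, the only results that we use without proof are Proposition \ref{exist} and Theorem \ref{shift}.

\medskip
The remaining sections contain the following.
\begin{itemize}
\item Section \ref{sec:tools} gives comparison inequalities and two criteria for localization.
\item Section \ref{sec:crit} sets up the coarse graining and proves Theorem \ref{crit}.
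\item Section \ref{sec:flow} derives the approximate Riccati equation.
\item Section \ref{sec:main} proves Theorem \ref{main}.
\item The Appendix recalls the random walk estimates that we need.
\end{itemize}

\section{Comparison inequalities and localization criteria}\label{sec:tools}

We fix $\gb_-\in(\gb_c^{\ann},\gb_c)$, take $\gb\in[\gb_-,\gb_c+1]$, and write $\tf=\tf(\gb,\rho)$. The positive constants $c,C$ may change from line to line and are uniform in $\gb$. There is an integer $\ell$ such that for all these $\gb$
\begin{equation}\label{gap}
\E[Z_\ell]\ge2 .
\end{equation}
This is our only use of Theorem \ref{shift}. From the Appendix we have
\begin{equation}\label{kernel}
p_a(x)\le p_a(0)\asymp(1+a)^{-d/2},\qquad p_a(x)\ge c\,a^{-d/2}e^{-C|x|^2/a}\quad\text{if }a\ge1 .
\end{equation}

Set $k(a,b):=p_{b-a}(Y_b-Y_a)$. On non-empty finite sets of times $\tau=\{a_1<\dots<a_n\}$ consider the measure
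\[
\Lambda(\mathrm d\tau):=\gb^n\prod_{i=1}^{n-1}k(a_i,a_{i+1})\dd a_1\cdots\mathrm da_n .
\]
For an integer $N\ge1$, let $W_N:=\Lambda(\tau\subset[0,N])$. Expanding the exponential gives
\[
W_N=\gb N+\gb^2\!\!\iint_{0<a<b<N}\!\!Z_{[a,b]}\dd a\dd b,\qquad
S_N=1+\int_{\tau\subset[0,N]}\!\!k(0,\min\tau)\Lambda(\mathrm d\tau)=1+\gb\int_0^NZ_a\dd a .
\]
Let $Z_N^*:=\max_{0\le b\le N}Z_b$ and $Q_N:=\max_{0\le a\le b\le N}Z_{[a,b]}$, both maxima being over integers. Since $Z_{[a,b]}\le S_{[a,b]}$ and $k\le1$, we have $Q_N\le1+W_N$. Finally set
\[
\theta:=\frac2d,\qquad U_N:=S_N^\theta,\qquad V_N:=\frac{W_N^\theta}N,\qquad V_N^*:=\frac{Q_N^\theta}N,\qquad\omega_N:=\sup_{a,b\le N}\frac{|Y_a-Y_b|}{\sqrt N}.
\]
Doob's inequality gives $\E[\omega_N^2]\le C$. These variables are defined on other intervals by translation, and those attached to disjoint intervals are independent.

\subsection{Sums and maxima}

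Let $\nu$ be the sum of the Lebesgue measure and the counting measure on $\Z$. Throughout, $\phi$ denotes any continuous, concave, non-decreasing function on $[0,\infty)$ with $\phi(0)=0$.

\begin{lemma}\label{summax}
Let $r\in(0,1]$, and suppose that $\E[Z_\ell^r]\ge2$ for some integer $\ell$. Let $(\zeta_a)_{a\in[0,N]}$ be non-negative, right-continuous and adapted, with $\zeta_b\ge\zeta_aZ_{[a,b]}^r$ for $a\le b$. Then, with $C=C(\ell)$,
\[
\E\,\phi\Big(\int_{[0,N]}\zeta\dd\nu\Big)\le C\,\E\,\phi\Big(\max_{a\in\Z\cap[0,N]}\zeta_a\Big).
\]
\end{lemma}

\begin{proof}
By taking mixtures and increasing limits, it is enough to treat $\phi(y)=x\wedge y$. Let $\zeta^*:=\sup_{[0,N]}\zeta$ and $A:=e^{\gb\ell}$. Fix $a\in[0,\ell)$ with $a\le N$. Set $\xi_j:=\zeta_{a+j\ell}\wedge Ax$ for $j\le n$, where $n$ is the last index with $a+n\ell\le N$. Let $\sigma$ be the first $j$ with $\xi_j>x$, or $n$ if there is none.

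If $j<\sigma$ then $\xi_{j+1}\ge\xi_jZ^r_{[a+j\ell,a+(j+1)\ell]}$, because the last factor is at most $A$. Thus $\xi_{j+1}-\xi_j$ has conditional mean at least $\xi_j$, and
\[
\E\sum_{j\le\sigma}\xi_j\le2\E[\xi_\sigma]\le2A\,\E[x\wedge\zeta^*].
\]
Integrating with respect to $\nu(\mathrm da)$ gives $\E[\int\zeta\dd\nu;\zeta^*\le x]\le C\E[x\wedge\zeta^*]$. Hence $\E[x\wedge\int\zeta\dd\nu]\le C\E[x\wedge\zeta^*]$.

It remains to pass to integer times. Stop $\zeta$ when it first exceeds $y$. With probability at least $e^{-\rho}$ the walk $Y$ does not jump before the next integer, and the partition function of that interval is then at least $e^{-1}$. So $\P(\max_{\Z\cap[0,N]}\zeta\ge y/e)\ge e^{-\rho}\P(\zeta^*>y)$.
\end{proof}

\begin{cor}\label{twosided}
Let $r$ be as in Lemma \ref{summax}. Let $w$ be positive, continuous and non-increasing, and put $H(a,b):=(w(a)Z_{[a,b]}w(N-b))^r$ for $0\le a\le b\le N$. Then
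\[
\E\,\phi\Big(\iint H\dd\nu\dd\nu\Big)\le C\,\E\,\phi\Big(\max_{a,b\in\Z}H(a,b)\Big).
\]
In particular, by \eqref{gap}, $\E\,\phi(W_N)\le C\,\E\,\phi(Q_N)$.
\end{cor}

\begin{proof}
Apply the lemma to $b\mapsto\int_{[0,b]}H(a,b)\nu(\mathrm da)$. The resulting maximum is at most $\int\max_{b\in\Z}H(a,b)\,\nu(\mathrm da)$. Now apply the lemma in reversed time to $a\mapsto\max_{b\in\Z}H(a,b)$. Reversal preserves the law of the increments of $Y$, and exchanging left and right limits affects almost surely only a $\nu$-null set.
\end{proof}

Using \eqref{super} at successive passage times above $x$, we also get
\begin{equation}\label{supertail}
\P(Z^*_{nN}\ge x^n)\ge\P(Z_N^*\ge x)^n .
\end{equation}

\begin{lemma}\label{tail}
Fix $N$ and write $U=U_N$, $u=\E[U]$ and $v=\E[U\log U]/u$.
\begin{itemize}
\item[(i)] Let $A\ge1$. Suppose that $\P(Q_{nN}\ge x)\le C_NnA^nx^{-\theta}$ for all $n,x\ge1$ and some $C_N<\infty$. Then
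\[
\P(Z^*_N\ge x)\le Ax^{-\theta},\qquad\P(U>x)\le CA/x,\qquad u\le2+CAv .
\]
\item[(ii)] There is $c_0>0$, independent of $N$, such that $\E[U^{1+s}]\le6u$ for $s\le c_0/u$. Moreover $v\le Cu$, and $\E[U^{1+s}]\ge ue^{sv}$ for all real $s$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $n\to\infty$ in \eqref{supertail} to get the first bound. Lemma \ref{summax} with $\zeta=Z$ then gives $x\P(S_N>x)\le C\E[x\wedge Z_N^*]\le CAx^{1-\theta}$, which is the second. For the third, Markov's inequality gives $u\le2\E[U;U\le e^{2v}]$, and we apply the second.

(ii) Define
\[
\hat S_a:=\gb\int_a^Np_b(0)S_{[b,N]}\dd b,\qquad\text{and note that}\quad S_N=1+\gb\int_0^Nk(0,b)S_{[b,N]}\dd b .
\]
We have $x\wedge\hat S_0=\gb\int_0^N\ind_{\{\hat S_b\le x\}}p_b(0)S_{[b,N]}\dd b$. Replacing $p_b(0)$ by $k(0,b)$ in this integral gives a variable smaller than $x\wedge S_N$. The factor $k(0,b)$ is independent of the other factors and has mean $p_{(1+\rho)b}(0)\ge cp_b(0)$. Therefore $\E[x\wedge\hat S_0]\le C\E[x\wedge S_N]$ for all $x$, and so $\E[(1+\hat S_0)^q]\le C_1\E[S_N^q]$ for all $q\in(0,1]$.

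For every starting point of $X$, the free partition function on $[0,N]$ is at most $1+\hat S_0$. The strong Markov property at the time when $S$ reaches $e^{y/\theta}$ thus gives, for $y\ge0$ and $0\le s\le1/4$,
\[
\E[U^{1+s};U>e^y]\le C_1e^{(1+s)y}\,\P(U>e^y)\,\E[U^{1+s}].
\]
Since $\int_0^\infty e^y\P(U>e^y)\dd y<u$, there is $y\le u/c_0$ with $e^y\P(U>e^y)\le c_0$. Take $c_0\le1/4$ with $C_1ec_0\le1/2$. For $0\le s\le c_0/u$ we obtain $\E[U^{1+s}]\le2\E[U^{1+s};U\le e^y]\le2eu$. The case $s<0$ is trivial since $U\ge1$. The bound $\E[U^{1+s}]\ge ue^{sv}$ is Jensen's inequality, and at $s=c_0/u$ it gives $v\le Cu$.
\end{proof}

\subsection{Two criteria for localization}

\begin{lemma}\label{rare}
There is $K_0$ such that $y\,\P(V_N^*\ge y)\ge K_0$ implies $\tf\ge1/(yN)$.
\end{lemma}

\begin{proof}
Let $N':=\lceil1/\P(V^*_N\ge y)\rceil N\le2yN/K_0$. A block of length $N'$ contains, with probability at least $1/2$, a stretch $[a,b]$ with $Z_{[a,b]}^\theta\ge K_0N'/2$. Among $2n+1$ consecutive blocks, select such a stretch in each even block that has one. Almost surely, at least $n/3$ stretches are selected when $n$ is large.

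A gap $[b,a]$ in their complement which meets $h$ blocks has length between $hN'/3$ and $hN'$. By \eqref{kernel} and the Cauchy--Schwarz inequality,
\[
\theta\log Z_{[b,a]}\ge\theta\log k(b,a)\ge-\log N'-C\sum(1+\omega^2),
\]
the sum being over these $h$ blocks. Each block meets at most two gaps. By \eqref{super} and the law of large numbers, $2\theta N'\tf\ge\frac13\log(K_0/2)-C$. Hence $\tf\ge1/N'$ if $K_0$ is large.
\end{proof}

The second criterion has a much weaker hypothesis, and is reduced to the first by a multi-scale argument.

\begin{proposition}\label{multi}
There is $K$ with the following property. If $V$ is either $V_N$ or $V_N^*$, if $x\ge1$, and if $\E[V;e^x\le V\le e^{2x}]\ge K/x$, then $\tf\ge e^{-9x}/N$.
\end{proposition}

\begin{proof}
Let $\chi_x(y):=(y\wedge e^{2x})\ind_{\{y\ge e^x\}}$ and let $K_1$ be large. Denote by $\mathcal P(N,x)$ the statement $\E[\chi_x(V_N^*)]\ge K_1/x$. The constants below do not depend on $K_1$.

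\smallskip
\emph{Step 1: if $x\ge K_1^{1/3}$, then $\mathcal P(N,x)$ implies $\mathcal P(N',x/2)$ for some $N'\le e^{7x/2}N$.}
Fix $R$ with $\P(\omega_N\le R)\ge1/2$ for all $N$. Define $V^\circ$ like $V_N^*$, with the restrictions $|Y_a|\le R\sqrt N$ and $|Y_N-Y_b|\le R\sqrt N$. Then $\P(V^\circ\ge y)\ge\frac14\P(V_N^*\ge y)$. Indeed, stopping at the smallest suitable $b$ shows that the second restriction costs at most a factor $2$. Stopping in reversed time at the largest suitable $a$ does the same for the first.

Take $M:=\lfloor e^{x/2}\rfloor$ blocks of length $N$, and let $\xi_i$ be the value of $\chi_x(V^\circ)$ in block $i$. After multiplication by independent Bernoulli variables we may assume $\E[\xi_i]=K_1/(4x)$. Then $\P(\xi_i\ne0)\le x^2e^{-x}$. For $j\ge i+2$, consider the event that $\xi_i,\xi_j$ are the only non-zero variables and that $\omega\le R$ on the interval between the two blocks. These events are disjoint, and each has conditional probability at least $1/4$ given non-zero values of $\xi_i,\xi_j$. On such an event, \eqref{super} and \eqref{kernel} give
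\[
V^*_{MN}\ge\eta:=\frac{c\,\xi_i\xi_j}{(j-i)M}\in[e^{x/2},e^{4x}].
\]
Set $\eta:=0$ elsewhere. Then $\E[\eta]\asymp(K_1/x)^2\log M\asymp K_1^2/x$.

For one of the seven values $z\in\{x/2,x,\dots,7x/2\}$, the variable $\eta':=\eta\ind_{\{e^z\le\eta\le e^{z+x/2}\}}$ has mean at least $cK_1^2/x$. Let $M':=\lfloor e^{z-x/2}\rfloor$ and $N':=M'MN$. Then $V^*_{N'}$ dominates the maximum of $M'$ independent copies of $\eta'/M'$. The non-zero values of this maximum lie in $[e^{x/2},2e^x]$. Since $M'\P(\eta'\ne0)\le Cx^5e^{-x/2}\le1/2$, we get $\E[\chi_{x/2}(V^*_{N'})]\ge\frac14\E[\eta']\ge2K_1/x$.

\smallskip
\emph{Step 2: if $x\ge K_1^{1/3}$, then $\mathcal P(N,x)$ implies $\tf\ge e^{-9x}/N$.}
Iterating Step 1 gives $\mathcal P(N'',x'')$ with $N''\le e^{7x}N$ and $x''\in[K_1^{1/3}/2,K_1^{1/3})$. We have
\[
\E[\chi_{x''}(V^*_{N''})]\le(1+x'')\sup_{y\le e^{2x''}}y\,\P(V^*_{N''}\ge y).
\]
The supremum is thus at least $K_1^{1/3}/2>K_0$, and Lemma \ref{rare} applies.

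\smallskip
\emph{Step 3.} If $K$ is large, the hypothesis of the proposition forces $x$ to be large, so the case $V=V_N^*$ follows. For $V=V_N$, note that $\min(e^{2x},V_N,V_N^{1/\theta}e^{x-x/\theta})$ is a concave function of $W_N$. Corollary \ref{twosided} and $1/\theta\ge3/2$ give
\[
\E[V_N;e^x\le V_N\le e^{2x}]\le Ce^{-x/4}+C\sum_{i=0}^3\E[\chi_{x/2^i}(V_N^*)].
\]
Hence $\mathcal P(N,x/2^i)$ holds for some $i\le3$, and Step 2 applies.
\end{proof}

At $\gb_c$ we have $\tf=0$. Lemmas \ref{rare} and \ref{tail}(i) and Proposition \ref{multi} then give, for all $N$ and $x\ge1$,
\begin{equation}\label{atcrit}
\P(Z_N^*\ge x)\le x^{-\theta},\qquad\P(U_N>x)\le\frac Cx,\qquad\E[V;V\ge e^x]\le\frac{2K}x\quad\text{for }V\in\{V_N,V_N^*\}.
\end{equation}
The middle bound is the first assertion of Theorem \ref{crit}.

\section{Proof of Theorem \ref{crit}}\label{sec:crit}

\subsection{Coarse graining}

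From now on $q:=\theta(1+s)$, and $s$ is always such that $q\in(0,1]$. The map $x\mapsto x^q$ is then subadditive.

To control jumps between adjacent blocks we use the weight $w_N(a):=(N/(1\vee a))^{d/4}$. Let
\begin{align*}
\bar W_N&:=\int_{\tau\subset[0,N]}w_N(\min\tau)\,w_N(N-\max\tau)\,\Lambda(\mathrm d\tau),&\bar V_N&:=\bar W_N^\theta/N,\\
\bar S_N&:=1+\int_{\tau\subset[0,N]}k(0,\min\tau)\,w_N(N-\max\tau)\,\Lambda(\mathrm d\tau),&\bar U_N&:=\bar S_N^\theta .
\end{align*}
Cut $[0,MN]$ into $M$ blocks of length $N$, and mark with a superscript $(i)$ the variables of block $i$. If $b$ is in block $i$ and $a$ in block $i'>i$, then \eqref{kernel} gives
\[
k(b,a)\le C((i'-i)N)^{-d/2}\,w_N(iN-b)\,w_N(a-(i'-1)N).
\]
For $I=\{i_1<\dots<i_n\}$, let $W(I)$ be the contribution to $W_{MN}$ of the sets $\tau$ that visit exactly the blocks of $I$. For $I\subset\{2,\dots,M\}$, let $S(I)$ be the contribution to $S_{MN}$ of the sets that visit the blocks of $I$, possibly the first block, and no other. In particular $S(\emptyset)=S_N$. With $i_0:=1$ we have
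\begin{equation}\label{blocks}
\frac{W(I)^\theta}N\le\bar V^{(i_1)}\prod_{l=2}^n\frac{C\bar V^{(i_l)}}{i_l-i_{l-1}},\qquad
S(I)^\theta\le\bar U_N\prod_{l=1}^n\frac{C\bar V^{(i_l)}}{i_l-i_{l-1}} .
\end{equation}

\begin{lemma}\label{finite}
{\rm(i)} One has $\E[W_{MN}^q]\le N^{1+s}(1+C\E[\bar V_N^{1+s}])^M$, and hence $\tf\le C\E[\bar V_N^{1+s}]/(qN)$.

{\rm(ii)} At $\gb_c$ one has $\E[\bar V_N^{1+s}]\ge cs$ for all $N$ and $s>0$.
\end{lemma}

\begin{proof}
For (i), raise \eqref{blocks} to the power $1+s$, drop the denominators and sum over $I$. For (ii), keep the denominators and use $\sum_hh^{-1-s}\le C/s$. If $\E[\bar V_N^{1+s}]<cs$ we get $\E[W_{MN}^q]=O(M)$, so that $\tf=0$. This condition is open in $\gb$, so it fails at $\gb_c$.
\end{proof}

\begin{proposition}\label{small}
At $\gb_c$ one has $\lim_N\E[V_N]=0$ and $\liminf_N\E[\bar V_N]=0$.
\end{proposition}

\begin{proof}
By Lemma \ref{summax} and \eqref{atcrit}, $\E[x\wedge\sum_{n\ge0}Z_n]=o(x)$ as $x\to\infty$. So $Z_n\to0$ almost surely. By \eqref{super} and \eqref{kernel}, the variable $V^*$ of the interval $[N,2N]$ is at most $Ce^{C\omega_{2N}^2}\sup_{n\ge N}Z_n^\theta$. Thus $V_N^*\to0$ in probability. This sequence is uniformly integrable by \eqref{atcrit}, and so $\E[V_N]\le C\E[V_N^*]\to0$.

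For the second claim, let $\alpha$ be the supremum of the numbers $r$ such that $\P(Z_N^*\ge x)\le x^{-r}$ for all $N$ and $x\ge1$. We have $\alpha\ge\theta$. For $q<\alpha$ the moments $\E[(Z_N^*)^q]$ are bounded, so $\E[Q_N^q]\le C_qN$. By \eqref{gap} there is $q<1$ with $\E[Z_\ell^q]>1$, and then $\E[Z_{n\ell}^q]\to\infty$. Hence $\alpha<1$. If $r\in(\alpha,1]$, then \eqref{supertail} shows that $\sum_{j\le n}\E[Z_j^r]$ grows exponentially. So Corollary \ref{twosided} applies to every such $r$.

Let $r\in(\alpha,1]$ and $0<q\le r$. Take integers $z\in[0,N)$ and $z'\in(2N,3N]$. Apply Corollary \ref{twosided} with exponent $1$ on $[z,z']$, and bound the maximum by an $\ell^r$ norm:
\[
\E[\bar W_{z'-z}^q]\le C\,\E\Big[\Big(\sum_{z\le a\le b\le z'}\big(w_{3N}(a-z)Z_{[a,b]}w_{3N}(z'-b)\big)^r\Big)^{q/r}\Big].
\]
Average over $z,z'$ by Jensen's inequality, and apply Corollary \ref{twosided} with exponent $r$ and $w=1$. We get
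\begin{equation}\label{average}
\min_{N<N'\le3N}\E[\bar W_{N'}^q]\le C_r\,H^{2q/r}\,\E[Q_{3N}^q],\qquad H:=\frac1N\sum_{a=0}^{3N}w_{3N}(a)^r .
\end{equation}
Suppose that $\alpha\ge2\theta$, and choose $\theta<q<\alpha<r<2q$. Then $H=O(N^{r/(2\theta)-1})$, and \eqref{average} gives $\min_{N'}\E[\bar V_{N'}^{1+s}]=O(N^{1-2q/r})\to0$. This contradicts Lemma \ref{finite}(ii). So $\alpha<2\theta$, and we may take $r<2\theta$ and $q=\theta$. Now $H$ is bounded, and \eqref{average} gives $\min_{N'}\E[\bar V_{N'}]\le C\E[V_{3N}^*]\to0$.
\end{proof}

\subsection{Rough recursions}

From here on, the integers $j$ and $t$ label the scales $N_j:=2^jN_0$. The integer $N_0$ and a number $\iota\in(0,1]$ will be chosen shortly. With all variables taken at $N=N_j$, define
\[
m_j(s):=\E[V^{1+s}],\quad u_j(s):=\E[U^{1+s}],\quad\bar m_j(s):=\E[(1+\iota\omega)\bar V^{1+s}],\quad\bar u_j(s):=\E[(1+\iota\omega)\bar U^{1+s}].
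\]
We omit the argument when it is $s$. These functions are continuous in $(\gb,s)$, and $u_j$ increases with $j$. By H\"older's inequality,
\begin{equation}\label{holder}
\bar m_j(s)\le C\,\bar m_j(s')^{(1+s)/(1+s')}\qquad\text{for }s\le s'.
\end{equation}

\begin{lemma}\label{rough}
Let $|s|\le1/4$ and $R\ge1$. Let $M=2^\Delta$, where the integer $\Delta\ge1$ satisfies $s\Delta\ge-1$ and $\Delta\bar m_j\le c$. Then, with constants independent of $N_0$ and $\iota$,
\begin{align}
m_{j+\Delta}&\le M^{-s}\E[V_{N_j}^{1+s};V_{N_j}>R]+R^2M^{-1/4}+C\Delta\bar m_j^2,\label{R1}\\
\bar m_{j+\Delta}&\le C\big(m_j+M^{-1/4}\bar m_j+\Delta\bar m_j^2\big),\label{R2}\\
u_{j+\Delta}&\le u_j+C\Delta\bar m_j\bar u_j,\label{R3}\\
\bar u_{j+\Delta}&\le C\big(u_j+M^{-1/2}\bar u_j+M\Delta\bar m_j\bar u_j\big).\label{R4}
\end{align}
\end{lemma}

\begin{proof}
We use \eqref{blocks} with $N=N_j$, subadditivity, and $\sum_{h\le M}h^{-1-s}\le C\Delta$. The sets $I$ with $n$ elements contribute at most $2\bar m_j(C\Delta\bar m_j)^{n-1}$ to $m_{j+\Delta}$, and at most $\bar u_j(C\Delta\bar m_j)^n$ to $u_{j+\Delta}$. This proves \eqref{R3}. For \eqref{R1}, treat together the singletons with $V^{(i)}\le R$. The sum of their $W^{(i)}$ is at most $M(RN)^{1/\theta}$, so they contribute at most $(RM^{\theta-1})^{1+s}\le R^2M^{-1/4}$.

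For the weighted quantities, fix the set of blocks that occur in a term of \eqref{blocks}. Let $\omega'$ be the value of $\omega_{MN}$ when the jumps of $Y$ in these blocks are erased. It is independent of these blocks and has bounded mean. Moreover
\[
1+\iota\omega_{MN}\le(1+\omega')\prod_i\big(1+\iota M^{-1/2}\omega^{(i)}\big),
\]
the product being over these blocks. In \eqref{R4} the new weight $w_{MN}$ is bounded when $I=\emptyset$, and costs a factor at most $M$ otherwise. This proves \eqref{R4}.

Let $\bar W(I)$ be the contribution of $I$ to $\bar W_{MN}$. Then $\bar W(I)^\theta/(MN)$ is at most $C(i_1(M+1-i_n))^{-1/2}$ times the first bound in \eqref{blocks}. When $I=\{i\}$ with $1<i<M$, we may replace $\bar V^{(i)}$ by $V^{(i)}$ in this bound. For each value of $i_n-i_1$, the sum over $i_1$ of $(i_1(M+1-i_n))^{-(1+s)/2}$ is at most $C$. So the interior singletons contribute at most $C(m_j+M^{-1/2}\bar m_j)$, the two extreme ones at most $CM^{-1/4}\bar m_j$, and the other sets at most $C\Delta\bar m_j^2$.
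\end{proof}

Fix a large integer $\Delta_0\ge4$, put $s_0:=1/\Delta_0$, and fix a small $\gep_0>0$. For $|s|\le s_0$ and $\bar m_j\le\gep_0$, we then have
\begin{equation}\label{contract}
\bar m_{j+\Delta_0}\le Cm_j+\tfrac12\bar m_j,\qquad\bar u_{j+\Delta_0}\le Cu_j+\tfrac12\bar u_j .
\end{equation}
The smallness required of $\gep_0$, here and below, depends only on the constants of Lemma \ref{rough}.

Given $\gep_1>0$, Proposition \ref{small} lets us choose $N_0$ and then $\iota$ so that, at $\gb_c$, $\bar m_0(0)\le\gep_1$ and $m_j(0)\le\gep_1$ for all $j$. For small $\gep_1$, \eqref{R2} and \eqref{contract} give $\bar m_j(0)\le C\gep_1$ for all $j$. By \eqref{holder} we can therefore fix $N_0$ and $\iota$ such that
\begin{equation}\label{start}
\bar m_j(s)\le\gep_0/2\qquad\text{for }\gb=\gb_c,\ j\ge0,\ -s_0\le s\le0 .
\end{equation}
Constants may now depend on $N_0$ and $\iota$. We say that $s\in[-s_0,s_0]$ is \emph{dilute up to $t$} if $\bar m_j(s)\le\gep_0$ for all $j<t$.

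\begin{lemma}\label{dilute}
Let $s$ be dilute up to $t$. Then $\bar u_j\le Cu_j$ for $j\le t$. If $1\le n\le t$ and $sn\ge-1$, then
\begin{equation}\label{cumul}
c\sum_{j=t-n}^{t-1}\bar m_j-C\le\log\frac{u_t}{u_{t-n}}\le C\sum_{j=t-n}^{t-1}m_j+C .
\end{equation}
If in addition $0\le s\le c_0/u_t(0)$, then
\begin{equation}\label{point}
\bar m_t(s)\le\frac Cn\Big(\frac{u_t(0)}{u_{t-n}(0)}\Big)^C .
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from \eqref{contract}. Below, $j$ ranges over $[t-n,t)$, and $m_j^>:=\E[V_{N_j}^{1+s};V_{N_j}>1]$.

Let $0<\eta\le\gep_0$ and $\Delta:=\lceil\eta^{-1/4}\rceil$. Suppose that $j+2\Delta<t$, that $\bar m_j\le\eta^{3/4}$, and that $m_j^>\le c_1\eta$ for a small constant $c_1$. By \eqref{R1} and \eqref{R2}, $m_{j+\Delta}\le2c_1\eta+C\eta^{5/4}$ and $\bar m_{j+\Delta}\le C\eta^{3/4}$. A second use of \eqref{R2} gives $\bar m_{j+2\Delta}\le\eta$. Consequently
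\[
\#\{j:\bar m_j>\eta\}\le2\lceil\eta^{-1/4}\rceil+\#\{j:m_j^>>c_1\eta\}+\#\{j:\bar m_j^{4/3}>\eta\}.
\]
Integrate over $\eta\in(0,\gep_0)$, and use $\bar m_j^{4/3}\le\bar m_j/2$. This gives
\begin{equation}\label{level}
\sum\bar m_j\le C+C\sum m_j^> .
\end{equation}
Together with \eqref{R3} for $\Delta=1$, this proves the upper bound in \eqref{cumul}.

For the lower bound, take four blocks of length $N=N_j$ and a large constant $R$. If $\omega\le R$ in the first three, then \eqref{kernel} gives $S_{4N}\ge S_N(1+c_R(V^{(3)})^{1/\theta})$. Keep only the event $V^{(3)}>1$, and use $\E[U^{1+s};\omega>R]\le\bar u_j/(\iota R)\le u_j/2$. We obtain
\[
\log(u_{j+2}/u_j)\ge c_R'\big(m_j^>-\bar m_j/(\iota R)\big).
\]
Summing over $j\le t-2$ and using \eqref{level} proves the lower bound, if $R$ is large enough.

Finally, for $s\ge0$, \eqref{R2} shows that $\bar m_t\le1$ and that $\bar m_{t-\Delta}\ge c\min(1/\Delta,\bar m_t)$ for $1\le\Delta\le n$. So $\sum\bar m_j\ge c\log(n\bar m_t/2)$. Insert this in \eqref{cumul}, and use $u_t(s)\le6u_t(0)$ and $u_{t-n}(s)\ge u_{t-n}(0)$. This gives \eqref{point}.
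\end{proof}

\subsection{Growth of the critical moment}

Since $S$ is increasing, Theorem \ref{crit} will follow once we show that
\begin{equation}\label{linear}
ct\le u_t(0)\le Ct\qquad\text{for }\gb=\gb_c,\ t\ge1 .
\end{equation}

\textbf{Upper bound.} Let $n:=\lceil u_t(0)/s_0\rceil$ and $s:=-1/n$. By Lemma \ref{tail}(ii), $u_t(s)\ge cn$. By \eqref{atcrit}, $u_{t+n}(s)\le Cn$ and $m_j(0)\le e\,m_j(s)+2K/n$. In view of \eqref{start} we may apply \eqref{cumul} between the scales $t$ and $t+n$, first at $s$ and then at $0$. This gives successively
\[
\sum m_j(s)\le C,\qquad\sum m_j(0)\le C,\qquad u_{t+n}(0)\le Cu_t(0).
\]
Define $t_0:=0$ and $t_{i+1}:=t_i+\lceil u_{t_i}(0)/s_0\rceil$. For $t\in[t_{i+1},t_{i+2}]$ we get $u_t(0)\le C^2u_{t_i}(0)\le C^2t$.

\smallskip
\textbf{Lower bound.} We first check that $s:=c_2/u_t(0)$ is dilute up to $t$, if $c_2\le c_0\wedge s_0$ is small. Since $m_j(0)\to0$, \eqref{cumul} gives $\limsup_ju_j(0)/u_{j-n}(0)\le C$ for each $n$, with $C$ independent of $n$. Choose $n$, and then $j_0$, so that the right side of \eqref{point} is less than $\gep_0$ at all scales $j\ge j_0$. For small $c_2$, continuity and \eqref{start} give $\bar m_j(s)\le\gep_0$ for $j\le j_0$. Induction with \eqref{point} extends this to all $j\le t$.

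By Lemma \ref{finite}(ii), $\bar m_j(s)\ge cs$. So \eqref{cumul} gives $csn-C\le\log(6u_t(0)/u_{t-n}(0))$ for all $n\le t$. Take $n:=\lceil C_2u_t(0)\rceil$ with $C_2$ large. Then either $t<n$ or $u_{t-n}(0)\le u_t(0)/2$. In the second case we repeat the argument from $t-n$. This yields $t\le4C_2u_t(0)$. \qed

\section{The renormalization flow}\label{sec:flow}

We say that $s$ is \emph{$A$-regular up to $t$} if $|s|\le A/t$ and $\bar m_j(s)\le A/j$ for $1\le j\le t$. In what follows $A$ is fixed, $t$ is large and $\gb$ is close to $\gb_c$, in a way that may depend on $A$. A regular exponent is then dilute: for $j\le A/\gep_0$ this follows from \eqref{start} and continuity. By \eqref{holder}, if $s$ is $A$-regular up to $t$, then every $s'\in[-A'/t,s]$ is regular up to $t$, with a constant depending on $A$ and $A'$.

We write $o_*(1)$ for a quantity that tends to $0$ as $t\to\infty$, uniformly in $\gb$ and in the exponents considered, and that is $O(t^{-c})$ when \eqref{H} holds. Let $g$ be the centered Gaussian density with the covariance of $J$, and let
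\[
\kappa:=\int g(\sqrt\rho\,x)^\theta g(x)\dd x .
\]
We follow the flow along perfect squares. For a square $j$, let $j^+$ be the next square and $h_j:=(j^+-j)\log2$.

\begin{proposition}\label{flow}
Let $t\le t'\le4t$ be squares, and let $s$ and $s_*$ be $A$-regular up to $t'$. For the squares $j\in[t,t')$ one has
\begin{align}
m_{j^+}(s)-m_j(s)&=h_j\big(\kappa m_j(s)^2-s\,m_j(s)\big)-r_j+\mathcal E_j/t,\label{flowm}\\
\log u_{j^+}(s)-\log u_j(s)&=h_j\,\kappa\,m_j(s)+\mathcal E_j',\label{flowu}
\end{align}
where $r_j\ge0$ depends only on $(j,\gb,s_*)$, and $\sum_j(|\mathcal E_j|+|\mathcal E_j'|)=o_*(1)$.
\end{proposition}

\begin{proof}
Let $N=N_j$, $\Delta=j^+-j\asymp\sqrt t$ and $M=2^\Delta$, so that $h_j=\log M$ and $M^s=1+O(t^{-1/2})$. Call block $i$ \emph{high} if $V^{(i)}>M^3$. This has probability at most $M^{-3}$. Let $e_j:=\E[V_N^{1+s};V_N\le M^3]$. We will show that
\begin{equation}\label{errors}
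\sum_je_j=O(1/t),\qquad|\mathcal E_j|+|\mathcal E_j'|=O(\Delta e_j)+o_*(\Delta/t).
\end{equation}
This suffices, because there are $O(\sqrt t)$ squares in the range.

\smallskip
\emph{Step 1: the blocks that are not high.} Let $j'$ be the $28$th square after $j$, so that $j'-j\ge28\Delta$. By \eqref{R1} with $R=M^3$, we have $e_j\le m_j-m_{j'}+O(\Delta/t^2)$. The sum over $j$ telescopes, which gives the first part of \eqref{errors}.

\smallskip
\emph{Step 2: single blocks.} Let $\Sigma:=\sum_iW^{(i)}$, $\xi:=\Sigma^\theta/(MN)$ and $\xi_i:=V^{(i)}/M$. Then
\[
\E[\xi^{1+s}]=M^{-s}m_j-r_j(s),\qquad\text{where }r_j(s):=\E\Big[\sum_i\xi_i^{1+s}-\xi^{1+s}\Big].
\]
The integrand is non-negative, and for each $i$ it is at most $\sum_{l\ne i}\xi_l^{1+s}$. By independence, the event that some block is high contributes $O(M^{-2})$ to $r_j(s)$, and likewise to $r_j(s_*)$. Outside this event, $\xi$ and all the $\xi_i$ lie in $[0,M^3]$. On this interval $|x^{1+s}-x^{1+s_*}|\le O(\Delta/t)x^{1+s}+M^{-2}$, as one sees by separating the case $x<M^{-3}$. With $r_j:=r_j(s_*)$ we get
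\begin{equation}\label{single}
\E[\xi^{1+s}]=(1-sh_j)m_j-r_j+O(\Delta e_j/t)+o_*(\Delta/t^2).
\end{equation}

\emph{Step 3: pairs of blocks.} Let $i'=i+n$ with $n\ge2$. Let $\Gamma$ be the increment of $Y$ over the blocks strictly between $i$ and $i'$, and put $G:=g(\Gamma/\sqrt{(n-1)N})$. This bounded variable is independent of the blocks $i$ and $i'$. By \eqref{lclt} applied to $Y$, we have $\E[G^q]=\kappa+o_*(1)$. By \eqref{lclt} and the smoothness of $g$, uniformly for $b$ in block $i$ and $a$ in block $i'$,
\[
\big|(nN)^{d/2}k(b,a)-G\big|\le\gep_{ii'}:=o_*(1)+C(1+\omega^{(i)}+\omega^{(i')})/\sqrt n .
\]
Therefore
\begin{equation}\label{pair}
\frac{W(\{i,i'\})^q}{N^{1+s}}=\Big(\frac{V^{(i)}V^{(i')}}n\Big)^{1+s}\big(G^q+O(\gep_{ii'}^q)\big).
\end{equation}
Thanks to the factor $1+\iota\omega$ in $\bar m_j$, the error term has mean at most $n^{-1-s}\bar m_j^2(o_*(1)+Cn^{-q/2})$. Also $\sum_{n=2}^{M-1}(1-n/M)n^{-1-s}=h_j+O(1)$, because $|s|\Delta^2=O(1)$.

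We estimate $\Pi:=\E[W_{MN}^q-\Sigma^q]/(MN)^{1+s}$. For an upper bound use $W_{MN}^q-\Sigma^q\le\sum_{|I|\ge2}W(I)^q$. By \eqref{blocks}, adjacent pairs contribute $O(t^{-2})$ and sets with at least three elements contribute $O(\Delta^2t^{-3})$. So \eqref{pair} gives
\[
\Pi\le\kappa h_jm_j^2+o_*(\Delta/t^2).
\]
For a lower bound, restrict the expectation to the disjoint events that $i$ and $i'$ are the only high blocks. On such an event $W_{MN}^q-\Sigma^q\ge W(\{i,i'\})^q-\Sigma^q$, and
\[
\frac{\Sigma^q}{N^{1+s}}\le M\big(V^{(i)}\vee V^{(i')}\big)^{1+s}\le\frac CM\Big(\frac{V^{(i)}V^{(i')}}n\Big)^{1+s}.
\]
Requiring that no other block is high changes $\E[G^q]$ by $O(M^{-2})$. Hence
\[
\Pi\ge\kappa h_j(m_j-e_j)^2-o_*(\Delta/t^2).
\]
Since $m_{j^+}=\E[\xi^{1+s}]+\Pi$, these two bounds and \eqref{single} prove \eqref{flowm}, with the error claimed in \eqref{errors}.

\smallskip
\emph{Step 4: the free partition function.} For $i=n+1\ge3$, the same kernel estimate between the blocks $1$ and $i$ gives
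\[
S(\{i\})^q=\Big(\frac{U_NV^{(i)}}n\Big)^{1+s}\big(G^q+O(\gep_{1i}^q)\big).
\]
Recall that $\bar u_j\le Cu_j$. By \eqref{blocks}, the set $\{2\}$ and the sets with at least two elements contribute $O(u_j/t)$. Subadditivity thus gives $u_{j^+}/u_j\le1+\kappa h_jm_j+o_*(\Delta/t)$.

On the event that $i$ is the only high block among $2,\dots,M$, we have $S_{MN}^q-S_N^q\ge S(\{i\})^q-S_N^q$ and $S_N^q\le CM^{-2}(U_NV^{(i)}/n)^{1+s}$. Summing over these disjoint events gives $u_{j^+}/u_j\ge1+\kappa h_j(m_j-e_j)-o_*(\Delta/t)$. Taking logarithms proves \eqref{flowu} and completes \eqref{errors}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:main}

In this section we write $\gb=\gb_ce^\gd$, with $\gd$ small and of either sign. This change of parameter affects only the value of $\mathsf K$. When needed, the dependence on $\gd$ is shown by a superscript.

\subsection{A conserved quantity}

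Fix a large $B$. By \eqref{linear} we may assume that $2j/B\le u^0_j(0)\le Bj/2$ for all $j\ge1$. Define
\[
T=T(\gd):=\sup\{t\text{ a square}:\ j/B\le u_j^\gd(0)\le Bj\text{ for }1\le j\le t\}.
\]
By continuity and monotonicity in $\gb$, $T(\gd)$ increases to $T(0)=\infty$ as $\gd$ approaches $0$ from either side.

For large $t\le T$, the exponent $s=c_0/(Bt)$ is regular up to $t$, with a constant depending only on $B$. Indeed, as long as $s$ is dilute up to $j\le t$, \eqref{point} with $n=\lfloor j/2\rfloor$ gives $\bar m_j(s)\le C_B/j$. This is less than $\gep_0$ beyond a fixed scale, and the earlier scales are covered by \eqref{start} and continuity.

Put $v_t:=u_t'(0)/u_t(0)$. Since $\bar m_t(0)\le\gep_0$, Lemmas \ref{finite}(i) and \ref{tail} give, for large $t\le T$,
\begin{equation}\label{uv}
c\,u_t(0)\le v_t\le C\,u_t(0),\qquad\text{with $c,C$ independent of $B$.}
\end{equation}

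If $\gd\ne0$, then $T$ is finite. For $\gd>0$ this holds because $0<\tf\le C/N_t$ for $t\le T$, by Lemma \ref{finite}(i). For $\gd<0$, Jensen's inequality gives $S_N^\gd\le(S_N^0)^{\gb/\gb_c}$, so $u_t(0)$ is bounded by \eqref{atcrit}. Only the upper constraint in the definition of $T$ can fail when $\gd>0$, and only the lower one when $\gd<0$. Since $u_T(0)\le u_{T^+}(0)\le2u_T(0)$ by \eqref{R3}, we get
\begin{equation}\label{exit}
u_T(0)\ge BT/2\quad\text{if }\gd>0,\qquad u_T(0)\le2T/B\quad\text{if }\gd<0 .
\end{equation}

The unknown term $r_j$ cancels when we subtract \eqref{flowm} at $-s$ from \eqref{flowm} at $s$. This suggests defining
\[
y_t(s):=\kappa\,\frac{m_t(s)-m_t(-s)}s-1,\qquad\Phi_t(s):=\frac{y_t(s)}{u_t(s)u_t(-s)} .
\]
The functions $m_t,u_t,y_t$ are entire, and $y_t(0)=2\kappa\E[V_{N_t}\log V_{N_t}]-1$. For large $t\le T$ and complex $|s|\le c_0/(Bt)$, we have $|m_t(s)|=O(1/t)$ and $|u_t(s)|\le6u_t(0)$. By Cauchy's estimates, on a smaller disc $|s|\le c/t$,
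\begin{equation}\label{cauchy}
|u_t(s)-u_t(0)|\le u_t(0)/2,\qquad y_t(s)=O(1),\qquad\Phi_t(s)=O(t^{-2}),
\end{equation}
and each derivative in $s$ costs a factor $O(t)$.

\begin{lemma}\label{conserved}
Let $D(\gd):=\Phi^\gd_{T(\gd)}(0)$ for $\gd\ne0$, and $D(0):=0$. If $B$ is large enough, the following hold for squares $t\le t'\le T$.
\begin{itemize}
\item[(i)] $\Phi_t(0)=D(\gd)+o_*(t^{-2})$.
\item[(ii)] Under \eqref{H}, $|\Phi_{t'}''(0)-\Phi_t''(0)|\le Ct^{-c}$.
\item[(iii)] For small $\gd\ne0$, $D(\gd)$ has the sign of $\gd$, and $|D(\gd)|\asymp T(\gd)^{-2}$.
\end{itemize}
\end{lemma}

\begin{proof}
First let $t'\le4t$. Apply Proposition \ref{flow} with $s_*=0$ to the real exponents $|s|\le c/t$. Let $\gep=o_*(1)$ bound the total error, with $\gep\ge t^{-1/2}$. Put $a_j:=\kappa h_j(m_j(s)+m_j(-s))$, so that $\sum a_j=O(1)$ and $\sum a_j^2=O(t^{-1/2})$. Subtracting \eqref{flowm} at $\pm s$ gives
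\[
y_{j^+}(s)=(1+a_j)\,y_j(s),
\]
up to errors of total size $O(\gep/(t|s|))$. Adding \eqref{flowu} at $\pm s$ shows that $\log(u_j(s)u_j(-s))$ increases by $a_j$, up to errors of total size $O(\gep)$. Hence
\begin{equation}\label{wronski}
|\Phi_{t'}(s)-\Phi_t(s)|=O(\sqrt\gep\,t^{-2})
\end{equation}
for $\sqrt\gep/t\le|s|\le c/t$. This extends to smaller $|s|$, since $\Phi'=O(1/t)$. Since $\Phi'''=O(t)$, a second difference with step $\gep^{1/6}/t$ gives $|\Phi''_{t'}(0)-\Phi''_t(0)|=O(\gep^{1/6})$. Summing this bound and \eqref{wronski} over the scales $4^it$ proves (i) and (ii). For $\gd=0$ we also use $\Phi_t(0)\to0$.

Next, subtract \eqref{flowu} at $\pm s$, with $s=\sqrt\gep/t$, and divide by $2s$. By \eqref{cauchy},
\[
v_{t'}-v_t=\frac12\sum_jh_j(1+y_j(0))+o(t).
\]
By (i), $y_j(0)=y_T(0)\,u_j(0)^2/u_T(0)^2+o(1)$ as $j\to\infty$. Summing over the scales below $T$, we find that, as $\gd\to0$,
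\[
v_T=\frac{\log2}2\,T\,\big(1+\vartheta\,y_T(0)+o(1)\big)\qquad\text{for some }\vartheta=\vartheta(\gd)\in[0,1].
\]
Compare this with \eqref{uv} and \eqref{exit}. If $B$ is large, we get $y_T(0)\ge1$ for $\gd>0$ and $y_T(0)\le-1/2$ for $\gd<0$. With \eqref{cauchy}, this proves (iii).
\end{proof}

The value of $B$ is now fixed.

\subsection{Dependence on the temperature}

\begin{lemma}\label{convex}
As $\gd\to0$, one has $|D(\gd)|=|\gd|^{1+o(1)}$. Under \eqref{H}, $D(\gd)/\gd$ has a limit $D_+\in(0,\infty)$ as $\gd\downarrow0$.
\end{lemma}

\begin{proof}
In this proof $y_t^\gd$ and $u_t^\gd$ denote the values at $s=0$. Both $W_N$ and $S_N$ are power series in $\gb$ with non-negative coefficients. So $\log V_N$, $\log U_N$ and $\log u_t^\gd$ are convex in $\gd$. The function $x\mapsto e^x\max(x,0)$ is convex and non-decreasing. Moreover $\E[V|\log V|;V\le1]\le C\sqrt{m_t(0)}$ for $V=V_{N_t}$. Thus, on the interval $\{\gd:T(\gd)\ge t\}$, $y_t^\gd$ is within $O(t^{-1/2})$ of a convex function. Since $y_t^0=o_*(1)$, for $\lambda\in(0,1]$ we have
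\begin{equation}\label{conv}
y_t^{\lambda\gd}\le\lambda y_t^\gd+o_*(1)\ \text{ if }t\le T(\gd),\qquad y_t^\gd+y_t^{-\gd}\ge-o_*(1)\ \text{ if }t\le T(\gd)\wedge T(-\gd).
\end{equation}

\emph{The exponent.} Use the first inequality at $t=T(\pm\gd)$, with Lemma \ref{conserved}. For each $\lambda$, and for $\gd>0$ small enough depending on $\lambda$, we get
\[
D(\lambda\gd)\le C\lambda D(\gd),\qquad|D(-\lambda\gd)|\ge c\lambda|D(-\gd)|,
\]
where $c,C$ do not depend on $\lambda$. Iterate these bounds, interpolate by the monotonicity of $T$, and let $\lambda\to0$. This gives $D(\gd)\le\gd^{1-o(1)}$ and $|D(-\gd)|\ge\gd^{1+o(1)}$. The first claim then follows from
\begin{equation}\label{sym}
|D(-\gd)|\le CD(\gd).
\end{equation}
If $T(\gd)\le T(-\gd)$, this inequality follows from Lemma \ref{conserved}(iii). Otherwise it follows from the second part of \eqref{conv} at $t=T(-\gd)$.

\smallskip
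\emph{The limit.} Assume \eqref{H}, and let $a>0$ be such that the terms $o_*(1)$ in \eqref{conv} and Lemma \ref{conserved}(i) are $O(t^{-a})$. Fix $\gep>0$ with $(2+a)(1/2-\gep)>1$. For small $\gd$ of either sign, let $t$ be the largest square below $|\gd|^{-1/2+\gep}$, and let $\gd_1:=|\gd|^{1-\gep}$.

By the first part, $t\le T(\pm\gd_1)$. So $\log u_t$ varies by at most $2\log B$ on $[-\gd_1,\gd_1]$. By convexity, $u_t^{\gd'}=u_t^0(1+O(|\gd|^\gep))$ for $|\gd'|\le|\gd|$. For these $\gd'$, Lemma \ref{conserved}(i) gives $y_t^{\gd'}/(u_t^0)^2=D(\gd')+O(|\gd|^{1+c})$. Then \eqref{conv} yields
\[
\frac{D(\lambda\gd)}{\lambda|\gd|}\le\frac{D(\gd)}{|\gd|}+C|\gd|^c
\]
for $\lambda\in[1/2,1]$. By iteration the same holds for all $\lambda\in(0,1]$, with a larger $C$.

For $\gd>0$, this shows that $D(\gd)/\gd$ has a finite limit $D_+$. For small $\gd<0$ the right side is negative, because $D(\gd)/|\gd|=-|\gd|^{o(1)}$. Hence $\liminf_{\gd\uparrow0}|D(\gd)/\gd|>0$, and $D_+>0$ by \eqref{sym}.
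\end{proof}

\subsection{The scaling limit}

Now let $\gd\downarrow0$, and put $n:=D(\gd)^{-1/2}\asymp T$. For $x>0$ let $t(x)$ be the largest square below $xn/\log2$, so that $\log N_{t(x)}\sim xn$. Fix $x_0>0$ such that $t(2x_0)\le T$ for all small $\gd$. By \eqref{uv}, any sequence $\gd\downarrow0$ has a subsequence along which
\begin{equation}\label{gamma}
v_{t(x_0)}/u_{t(x_0)}(0)\longrightarrow\gamma\in[c,C].
\end{equation}
We work along such a subsequence, and set
\[
\sigma(x):=\frac1\gamma\cot\frac x{2\gamma},\qquad0<x<2\pi\gamma .
\]

\begin{lemma}\label{limit}
Let $\bar x\ge2x_0$ and $z_0<0$. Suppose that $z_0/n$ is regular up to $t(\bar x)$, with a constant independent of $\gd$. Then $\bar x\le2\pi\gamma$, and for $0<x<\bar x$ and real $z\le z_0$,
\begin{equation}\label{profile}
f_\gd(x,z):=\kappa n\,m_{t(x)}(z/n)\longrightarrow\frac{-\sigma'(x)}{\sigma(x)-z}.
\end{equation}
Moreover $\Phi''_{t(x_0)}(0)\to2\gamma^2$.
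\end{lemma}

The hypothesis holds for $\bar x=2x_0$ and every $z_0<0$.

\begin{proof}
It suffices to prove the claims along a further subsequence of any given subsequence.

\smallskip
\emph{Step 1: the limiting equation.} Let $\mathcal D_x$ be the half-plane $\{\Re z\le c/x\}$ for $x\le2x_0$, where $c$ is small, and the half-plane $\{\Re z\le z_0\}$ for $2x_0<x\le\bar x$. For $\Re s\le s'$, Jensen's inequality gives $|m_t(s)|\le m_t(s')^{(1+\Re s)/(1+s')}$. Hence $|f_\gd(x,z)|\le C/x+o(1)$ for $z\in\mathcal D_x$, locally uniformly, with $C$ independent of $z$.

Take $s_*=z_0/n$ in Proposition \ref{flow}, and let $R_\gd(x):=\kappa n\sum_{t(x)\le j<t(\bar x)}r_j$, the sum being over squares. For $x'<x$ and real $z\in\mathcal D_x$, \eqref{flowm} gives
\begin{equation}\label{riccati}
f_\gd(x,z)-f_\gd(x',z)=\int_{x'}^x(f_\gd^2-zf_\gd)(\xi,z)\dd\xi+R_\gd(x)-R_\gd(x')+o(1).
\end{equation}
The choice $z=z_0$, $x=\bar x$ shows that $R_\gd(x')\le C/x'+o(1)$. By Helly's theorem we may assume that $R_\gd$ converges pointwise to a non-increasing function $R$. The measure $r:=-\mathrm dR$ gives mass at most $C/x$ to $(x,\bar x)$.

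By Montel's theorem, we may also assume that $f_\gd(x,z)$ and $u_{t(x)}(z/n)/n$ converge in the interior of $\mathcal D_x$ for every rational $x\le2x_0$. By \eqref{riccati} and Gronwall's lemma, $f_\gd(x,z)$ then converges to a limit $f(x,z)$ for all $x$ and all real $z\in\mathcal D_x$. By \eqref{flowu}, for all $x\le2x_0$, $u_{t(x)}(z/n)/n$ converges to a limit $\mathcal U(x,z)$, and
\[
\mathcal U(x,z)=\mathcal U(x',z)\exp\int_{x'}^xf(\xi,z)\dd\xi .
\]
By Vitali's theorem, these limits and identities extend to complex $z$ in the interior of $\mathcal D_x$.

By \eqref{cauchy}, $|\mathcal U(x',z)|\asymp x'$ when $x'\le x_0$ and $|z|\le c/x'$. For any such $x'\le x$, define
\begin{equation}\label{psi}
\psi(x,z):=\mathcal U(x',z)^{-1}\exp\Big(-\int_{x'}^xf(\xi,z)\dd\xi\Big).
\end{equation}
This does not depend on $x'$. The limit of \eqref{riccati} becomes the linear equation
\begin{equation}\label{ode}
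\partial_x^2\psi+z\,\partial_x\psi=\psi\,r
\end{equation}
in the sense of distributions.

\smallskip
\emph{Step 2: $\psi$ is affine in $z$.} Fix $x<\bar x$, and take for $x'$ a continuity point of $R$. With $E_z(\xi):=(1-e^{-z\xi})/z$, the integral form of \eqref{ode} is
\[
\psi(x,z)=\psi(x',z)\big(1-f(x',z)E_z(x-x')\big)+\int_{x'}^xE_z(x-\xi)\,\psi(\xi,z)\,r(\mathrm d\xi).
\]
This Volterra equation has a unique solution, which is analytic in the disc $|z|<c/x'$. Letting $x'\to0$, we see that $\psi(x,\cdot)$ extends to an entire function.

For large $|z|$, choose $x'\asymp1/|z|$. Then $|\psi(x',z)|$, $|f(x',z)|$ and $r((x',x))$ are all $O(|z|)$. If $\Re z\ge z_0-1$, then $|E_z|\le C/|z|$ on $[0,\bar x]$, and Gronwall's lemma gives $|\psi(x,z)|\le C|z|$. If $\Re z<z_0-1$, then \eqref{psi} and $|f(\xi,z)|\le C/\xi$ give $|\psi(x,z)|\le C|z|^C$. By Liouville's theorem $\psi(x,\cdot)$ is a polynomial, and by the first bound its degree is at most one.

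\smallskip
\emph{Step 3: identification.} We compare powers of $z$ in \eqref{ode}. The terms in $z^2$ show that $\partial_z\psi$ does not depend on $x$. It equals $-\gamma$ by \eqref{gamma}. Write $\psi=\gamma(\tilde\sigma(x)-z)$. The remaining terms give
\[
r=-\tilde\sigma'\dd x,\qquad\tilde\sigma''=-\tilde\sigma\tilde\sigma' .
\]
So $2\tilde\sigma'+\tilde\sigma^2$ is constant, and $R$ is continuous. Hence $f$ is continuous in $x$, and $f=-\tilde\sigma'/(\tilde\sigma-z)$ everywhere. For $z$ in a complex neighborhood of $0$ we deduce that
\[
n^2\Phi_{t(x_0)}(z/n)\longrightarrow\gamma^2\big(z^2-2\tilde\sigma'-\tilde\sigma^2\big).
\]
Differentiating twice gives $\Phi_{t(x_0)}''(0)\to2\gamma^2$. At $z=0$ the left side tends to $1$ by Lemma \ref{conserved}(i), so $2\tilde\sigma'+\tilde\sigma^2=-\gamma^{-2}$. Finally $\tilde\sigma(0+)=\infty$, since $\mathcal U(x,0)\asymp x$. Thus $\tilde\sigma=\sigma$. As $\tilde\sigma$ is finite on $(0,\bar x)$, we have $\bar x\le2\pi\gamma$.
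\end{proof}

\subsection{Conclusion}

Fix $x_1<2\pi\gamma$ and $z_0<\min(0,\sigma(x_1))$. We claim that $z_0/n$ is regular up to $t(x_1)$, with a constant independent of $\gd$.

Suppose that this is known up to $t(\bar x)$, for some $\bar x\in[2x_0,x_1]$. Let $x\in[x_0,\bar x)$. By \eqref{profile}, $m_{t(x)}(z_0/n)\le A_0/n$ for small $\gd$, where $A_0$ depends on $x_1$ and $z_0$ but not on $x$ or $\bar x$. Apply \eqref{R2} with $\Delta=\lfloor\sqrt n\rfloor$. Its last two terms are $o(1/n)$, so $\bar m_{t(x)+\Delta}(z_0/n)\le CA_0/n$. A second use of \eqref{R2} bounds $\bar m_j(z_0/n)$ by $C'A_0/n$ for the next $\gep n$ scales, where $\gep>0$ depends only on $A_0$ and $z_0$. Taking $x$ close to $\bar x$, we obtain regularity up to $t(\bar x+\gep/2)$. The claim follows in finitely many steps. In particular \eqref{profile} holds for all $x<x_1$ and $z\le z_0$.

\smallskip
\textbf{Upper bound.} Lemma \ref{finite}(i) with $s=z_0/n$ gives $\tf\le C/N_{t(x_1)}$. Letting $x_1\uparrow2\pi\gamma$, we get
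\[
\limsup n^{-1}\log\tf\le-2\pi\gamma .
\]

\textbf{Lower bound.} Let $\pi\gamma<x<x_1$, so that $\sigma=\sigma(x)<0$, and let $V=V_{N_{t(x)}}$. The function $f_\gd(x,\cdot)$ is the Laplace transform of the measure $\kappa n\,\E[V;n^{-1}\log V\in\mathrm d\xi]$. By \eqref{profile} and the continuity theorem for Laplace transforms, this measure converges vaguely to $|\sigma'|e^{|\sigma|\xi}\ind_{\{\xi>0\}}\mathrm d\xi$. The limiting density is at least $\sigma^2/2$ on $(0,\infty)$. With $\xi:=2\sqrt{\kappa K}/|\sigma|$ we obtain, for small $\gd$,
\[
\E[V;e^{n\xi}\le V\le e^{2n\xi}]\ge\frac{\xi\sigma^2}{4\kappa n}=\frac K{n\xi}.
\]
Proposition \ref{multi} gives $\liminf n^{-1}\log\tf\ge-x-9\xi$. As $x,x_1\uparrow2\pi\gamma$ we have $|\sigma|\to\infty$, so $\xi\to0$.

\smallskip
We have proved that, along any sequence satisfying \eqref{gamma},
\[
\log\tf(\gb_ce^\gd,\rho)\sim-\frac{2\pi\gamma}{\sqrt{D(\gd)}} .
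\]
Since $\gamma\in[c,C]$, part (i) of the theorem follows from Lemma \ref{convex}.

Now assume \eqref{H}. By Lemma \ref{conserved}(ii), $|\Phi''_{t(x_0)}(0)-\Phi_t''(0)|\le Ct^{-c}$ for each fixed large square $t$ and all small $\gd$. At fixed $t$, $\Phi''_t(0)$ is continuous in $\gd$. By Lemma \ref{limit}, it follows that
\[
2\gamma^2=\lim_{t\to\infty}(\Phi_t^0)''(0),
\]
the limit being along squares. So $\gamma$ does not depend on the subsequence. Lemma \ref{convex} then gives part (ii), with $\mathsf K=2\pi\gamma\sqrt{\gb_c/D_+}$. \qed

\appendix

\section{Random walk estimates}

The following facts are classical. The Fourier transform of $p_a$ is $e^{-a\Psi}$, where $\Psi(\xi):=\sum_xJ(x)(1-\cos(\xi\cdot x))$. It is positive, so $p_a(x)\le p_a(0)$. Irreducibility gives $\Psi(\xi)\ge c|\xi|^2$ on $[-\pi,\pi]^d$. Set
\[
\eta(a):=a^{-1/2}+\sum_{|x|>a^{1/4}}J(x)|x|^2 .
\]
Taylor's formula gives $|a\Psi(\xi/\sqrt a)-\frac12\sum_xJ(x)(\xi\cdot x)^2|\le C(1+|\xi|^4)\eta(a)$. By Fourier inversion,
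\begin{equation}\label{lclt}
\sup_x\big|a^{d/2}p_a(x)-g(x/\sqrt a)\big|\le C\eta(a)\qquad\text{for }a\ge1 .
\end{equation}
We always have $\eta(a)\to0$, and $\eta(a)=O((\log a)^{-\gep})$ under \eqref{H}. So $\eta(a)=o_*(1)$ for $a\ge cN_t$, as used in Section \ref{sec:flow}.

It remains to check the Gaussian lower bound in \eqref{kernel}. By \eqref{lclt} and irreducibility, $p_a(x)\ge c_Aa^{-d/2}$ for $a\ge1/2$ and $|x|\le A\sqrt a$, for every $A$. If $\sqrt a\le|x|\le a$, cut $[0,a]$ into $n=\lceil|x|^2/a\rceil$ equal parts. At each intermediate time, require the walk to be within $C\sqrt{a/n}$ of the corresponding point of the segment from $0$ to $x$. This gives $p_a(x)\ge c^n(a/n)^{-d/2}$. If $|x|>a$, follow a path of $n\le C|x|$ steps taken from a fixed finite generating subset of the support of $J$. This gives $p_a(x)\ge e^{-a}(ca/n)^n\ge e^{-C|x|^2/a}$.

\end{document}
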